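# No irrational number has linear complexity in two independent bases

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an irrational number cannot have block complexity $O(n)$ in two multiplicatively independent integer bases. More generally, irrational numbers of linear complexity in pairwise multiplicatively independent bases are algebraically independent. The method also applies to morphic words of exponential growth and to algebraic bases, and it proves the extension of Cobham's conjecture to algebraic bases. The main tool is a separation bound derived from the subspace theorem.

## 1. Introduction

For an infinite word $a=a_0a_1\cdots$ over a finite alphabet, let $p(n,a)$ be its number of distinct factors of length $n$. Write $p(n,\xi,b)$ when $a$ is the base-$b$ expansion of $\xi$. The word has *linear complexity* if $p(n,a)=O(n)$. Automatic words, Sturmian words and codings of interval exchanges are examples.

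A word is *morphic of exponential growth* if it is a letter-to-letter image of an infinite fixed point $w=\lim\sigma^m(c)$ of a morphism $\sigma$, where every letter occurs in $w$ and the incidence matrix of $\sigma$ has spectral radius greater than $1$. Such words can have quadratic complexity.

For a finite or infinite word with complex letters and $|\beta|>1$, put $[a]_\beta=\sum_n a_n\beta^{-n}$.

### Previous results

**Two bases.** Let $b,b'\ge2$ be multiplicatively independent integers. Furstenberg [14] conjectured that the normalized entropies of the two expansions of any irrational $\xi$ sum to at least $1$. By work of Shmerkin [20] and Wu [21], this holds outside a set of Hausdorff dimension zero. The numbers of linear complexity themselves form a set of dimension zero. Hochman [15] recently showed that some numbers of minimal complexity in base $b$ have maximal complexity in base $b'$.

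Whether an irrational number can have simple expansions in both bases is a problem studied by Bugeaud [8] and Bugeaud–Kim [10, Problem 1.2]. To my knowledge, the best results valid for all irrational numbers are these:

- Bugeaud and Kim [10] proved that $p(n,\xi,b)+p(n,\xi,b')-2n\to\infty$.
- Adamczewski and Faverjon [5] proved that no irrational number is automatic in both bases. They also proved that irrational automatic numbers in pairwise multiplicatively independent bases are algebraically independent [6]. Their method uses Mahler functional equations, which general words of linear complexity do not satisfy.

**Algebraic bases.** Let $\beta$ and the letters of $a$ lie in a number field $k$. For simple words one expects $[a]_\beta$ to be transcendental or in $k$. This is known in the following cases, among others:

- linear complexity, in integer, Pisot and Salem bases [1];
- morphic words of exponential growth, in integer bases [3];
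- automatic words [4] and Sturmian words [18], in all algebraic bases;
- fixed points of irreducible Pisot morphisms, assuming the Pisot conjecture if there are more than two letters [16];
- certain $S$-adic words with pure discrete spectrum [19].

Kebis, Luca, Ouaknine, Scoones and Worrell [16] formulate the statement for all morphisms of exponential growth and all algebraic bases, as an extension of Cobham's conjecture.

### New results

**Theorem 1.** *Let $b,b'\ge2$ be multiplicatively independent integers and let $\xi$ be an irrational real number. Then*
$$\limsup_{n\to\infty}\frac{p(n,\xi,b)+p(n,\xi,b')}{n}=\infty .$$
*If $\xi$ is not a Liouville number, the quotient tends to infinity.*

Automatic numbers are not Liouville numbers [2]. So, for example, the binary Thue–Morse constant $\xi$ satisfies $p(n,\xi,10)/n\to\infty$.

From now on, $k\subset\mathbb C$ is a number field and words take values in finite subsets of $k$.

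**Theorem 2.** *Let $\beta\in k$ with $|\beta|>1$. Suppose that $\liminf p(n,a)/n<\infty$, or that $a$ is morphic of exponential growth. Then $[a]_\beta$ is transcendental or lies in $k$.*

**Theorem 3.** *Let $\beta_1,\dots,\beta_r\in k$ be pairwise multiplicatively independent, with $|\beta_i|>1$. Suppose that each of the words $a^{(1)},\dots,a^{(r)}$ has linear complexity or is morphic of exponential growth. If none of the numbers $[a^{(i)}]_{\beta_i}$ lies in $k$, then they are algebraically independent.*

In particular, no irrational number is morphic of exponential growth in two multiplicatively independent integer bases. The proofs are ineffective. They give no explicit superlinear rate, and they do not prove Furstenberg's conjecture.

### Method

Eisenbrand, Haeberle and Singer [12] used the subspace theorem to bound a nonzero sum $\sum x_j\sqrt{a_j}$ from below. In their bound, the exponent of the size of the $x_j$ is governed by the number of coefficients, instead of the much larger degree that enters Liouville's inequality.

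We prove a bound of this kind with the square roots replaced by sums of $S$-units (Proposition 7). The loss depends only on the number and heights of the coefficients, and not on the number or heights of the units. The bound therefore extends to infinite sparse series. At every scale, a number of linear complexity is a linear combination of boundedly many such series.

The device of multiplying one small linear form by many monomials comes from Corvaja–Zannier [11] and Bugeaud–Corvaja–Zannier [9]. Proposition 8 is a relative of the gcd bounds in [9] and in Levin's work [17]. The plan of lifting numerical relations to formal ones and then separating variables follows [5]. The combinatorial step uses the standard cutting of a word at special factors, as in [13].

## 2. Numbers of finite rank

Let $h$ be the absolute logarithmic Weil height. Let $\beta\in k$ with $|\beta|>1$, and let $\mathcal L$ be an infinite set of positive integers.

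**Definition.** A family $(F_L)_{L\in\mathcal L}$ of complex numbers is *$\beta$-sparse* if for every $T>0$ there is an $N$ with the following property. For all large $L\in\mathcal L$, the number $F_L$ is within $e^{-TL}$ of a sum of at most $N$ terms $\pm\beta^{-t}$, with integers $0\le t\le NL$.

A number $\xi\in\mathbb C$ has *finite rank in base $\beta$, over $k$, along $\mathcal L$* if there are an integer $K$ and $\beta$-sparse families $F_1,\dots,F_K$ such that, for all large $L\in\mathcal L$,
$$\xi=\sum_{j=1}^K y_{j,L}F_{j,L},\qquad y_{j,L}\in k,\qquad h(y_{j,L})\le KL. \tag{1}$$

For sets $E_L\subset\mathbb Z_{\ge0}$, the family $\sum_{t\in E_L}\beta^{-t}$ is $\beta$-sparse whenever $\#(E_L\cap[0,TL])$ is bounded in $L$ for each fixed $T$. Also, $h([u]_\beta)=O(L)$ for words $u$ of length $O(L)$ over a fixed alphabet.

**Lemma 4.** *If $p(L,a)\le CL$ for all $L\in\mathcal L$, then $[a]_\beta$ has finite rank along $\mathcal L$.*

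*Proof.* If $a$ is ultimately periodic, then $[a]_\beta\in k$ and the claim is trivial. Assume it is not.

Given a large $L\in\mathcal L$, choose $n$ with $\lfloor L/2\rfloor\le n<L$ and $p(n+1,a)-p(n,a)\le2C$. Call a factor of length $n$ *special* if it has more than one extension to the right. There are at most $2C$ special factors. Mark the positions at which they start.

Among any $p(n,a)+1$ consecutive positions, one is marked. Otherwise some factor of length $n$ would recur with every intermediate extension forced, and $a$ would be ultimately periodic. So the marked positions $t_1<t_2<\cdots$ satisfy $t_1\le CL$ and $t_{i+1}-t_i\le CL+1$.

Let $u$ be the factor of length $n+1$ starting at $t_i$. The number of possible $u$ is bounded independently of $L$. Extensions are forced until the next marked position, so $u$ determines the block $B_u=a_{t_i}\cdots a_{t_{i+1}-1}$. Let $O_u$ be the set of all positions at which $u$ starts. These are all marked, so
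$$[a]_\beta=[a_0\cdots a_{t_1-1}]_\beta+\sum_u[B_u]_\beta\sum_{t\in O_u}\beta^{-t}.$$

Let $\pi\le L$ be the least period of $u$. Suppose that $t<t'$ lie in $O_u$ and $t'-t\le(n+1)/2$. Then $t'-t$ is a period of $u$, so $\pi\le t'-t$. The two occurrences overlap in at least $\pi$ letters, so their union has period $\pi$. Hence $t+\pi\in O_u$ and $t'-\pi\in O_u$.

It follows that each of the sets
$$O_u^+=\{t\in O_u:t-\pi\notin O_u\},\qquad O_u^-=\{t\in O_u:t+\pi\notin O_u\}$$
has all its gaps larger than $L/4$. Therefore
$$(1-\beta^{-\pi})\sum_{t\in O_u}\beta^{-t}=\sum_{t\in O_u^+}\beta^{-t}-\sum_{t\in O_u^-}\beta^{-t-\pi}$$
is $\beta$-sparse. The coefficients $[B_u]_\beta/(1-\beta^{-\pi})$ and $[a_0\cdots a_{t_1-1}]_\beta$ have height $O(L)$. ∎

**Lemma 5.** *If $a$ is morphic of exponential growth, then $[a]_\beta$ has finite rank along the set of all positive integers.*

*Proof.* Write $a=\tau(w)$ with $w=\lim\sigma^m(c)$, and let $\theta>1$ be the spectral radius. Let $\ell_m$ be the largest length of $\sigma^m(e)$ over all letters $e$. This is a norm of the $m$th power of the incidence matrix, so $\ell_m\asymp m^d\theta^m$ for some $d\ge0$.

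Given $L$, take the least $m$ with $\ell_m\ge L$. Then $\ell_m=O(L)$. Since $w=\sigma^m(w)$,
$$[a]_\beta=\sum_{e}[\tau\sigma^m(e)]_\beta\sum_{i:\,w_i=e}\beta^{-|\sigma^m(w_0\cdots w_{i-1})|},$$
where $e$ runs over the letters with $\sigma^m(e)$ nonempty. The exponents in each inner sum are distinct.

Choose $s_0$ such that $\sigma^{s_0}(c)$ contains every letter. Then
$$|\sigma^m(\sigma^{s+s_0}(c))|\ge\ell_{m+s}\gg\theta^sL$$
uniformly in $s\ge0$. So for each $T$ there is an $s$, independent of $L$, such that exponents at most $TL$ arise only from indices $i<|\sigma^{s+s_0}(c)|$. The inner sums are therefore $\beta$-sparse. ∎

## 3. The asymptotic setting

Normalize the absolute values of $k$ so that the product formula holds and $h(x)=\sum_v\log\max(1,|x|_v)$. Let $v_0$ be the place given by $k\subset\mathbb C$. The function $|\cdot|_{v_0}$ is a fixed power of the complex modulus, and we extend it to $\mathbb C$ accordingly. Fix a finite set $S$ of places, containing the archimedean ones, such that all bases under consideration are $S$-units.

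We use two classical theorems; see [7, §§7.2 and 7.4]. For $x\in k^n\setminus\{0\}$, write $\|x\|_v=\max_i|x_i|_v$ and $H(x)=\prod_v\|x\|_v$.

**Subspace theorem** (Schmidt, Schlickewei). *Let $n\ge2$ and $\varepsilon>0$. For each $v\in S$, let $\ell_{v,1},\dots,\ell_{v,n}$ be linearly independent linear forms on $k^n$. The nonzero $x\in k^n$ with*
$$\prod_{v\in S}\prod_{i=1}^n\frac{|\ell_{v,i}(x)|_v}{\|x\|_v}<H(x)^{-n-\varepsilon}$$
*lie in finitely many proper subspaces.*

**Unit equation theorem** (Evertse, van der Poorten–Schlickewei). *For $c_1,\dots,c_n\in k^*$, the equation $\sum c_iu_i=0$ has, up to scaling, finitely many solutions in $S$-units with no vanishing nonempty proper subsum.*

### The fields $\mathcal F$ and $\Omega$

To avoid repeated extraction of subsequences, fix a nonprincipal ultrafilter $\mathcal U$ on $\mathcal L$. "Almost all" refers to $\mathcal U$, and families that agree for almost all $L$ are identified.

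Let $\mathcal F$ be the set of families $z=(z_L)$ in $k$ such that
$$\mathsf h(z):=\lim_{\mathcal U}\frac{h(z_L)}L<\infty .$$
Both $\mathsf h(z+z')$ and $\mathsf h(zz')$ are at most $\mathsf h(z)+\mathsf h(z')$, and $\mathsf h(1/z)=\mathsf h(z)$. So $\mathcal F$ is a field. It contains $k$ as the constant families. The *height* of an element of $\mathcal F$ always means $\mathsf h$.

For $v\in S$, put
$$\operatorname{ord}_v z=-\lim_{\mathcal U}\frac{\log|z_L|_v}{L},\qquad \operatorname{ord}=\operatorname{ord}_{v_0}.$$
Each $\operatorname{ord}_v$ is a nonarchimedean valuation on $\mathcal F$, even when $v$ is archimedean. It is trivial on $k$, and $|\operatorname{ord}_vz|\le\mathsf h(z)$ for $z\ne0$.

The formula for $\operatorname{ord}$ also makes sense for families of complex numbers. The families of order $>-\infty$, modulo those of order $+\infty$, form a valued field (Robinson's asymptotic field). Let $\Omega$ be its completion. Both $\mathcal F$ and $\mathbb C$ embed in $\Omega$, and the embeddings agree on $k$. Every nonzero complex constant has order $0$.

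### Monomials

Let $\Gamma\subset\mathcal F^*$ be the group of elements represented by families of $S$-units. We call its elements *monomials*. Let $\Gamma_\beta$ be the subgroup of families $(\beta^{t_L})$ with integers $t_L=O(L)$. Define subrings of $\mathcal F$ by
$$R=k[\Gamma],\qquad R_\beta=k[\Gamma_\beta],$$
and let $\widehat R$ and $\widehat R_\beta$ be their closures in $\Omega$. For $\gamma\in\Gamma$ and $Q\in R$,
$$\sum_{v\in S}\operatorname{ord}_v\gamma=0,\qquad \mathsf h(Q)=\sum_{v\in S}\max(0,-\operatorname{ord}_vQ). \tag{2}$$
The second formula holds because the places outside $S$ contribute $O(1)$ to $h(Q_L)$.

Monomials that are pairwise nonproportional over $k$ are linearly independent over $k$. Indeed, in a minimal relation, the unit equation theorem confines the ratio of two terms to a finite set for almost all $L$, so this ratio is constant. Similarly, if a positive power of a monomial is constant, then the monomial is constant. Thus $\Gamma$ modulo constants is torsion-free.

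Let $R'$ denote either $R$ or $R_\beta$. By the last paragraph, every finite subset of $R'$ lies in a Laurent polynomial ring
$$A=k[x_1^{\pm1},\dots,x_d^{\pm1}]\subset R',\qquad d\ge1,$$
where the $x_i$ are algebraically independent monomials.

In the definition of sparseness, for each $T$, the number of terms and their signs are constant for almost all $L$. So a representation (1) gives the following identity in $\Omega$:
$$\xi=\sum_{j=1}^Ky_jF_j,\qquad y_j\in\mathcal F,\quad \mathsf h(y_j)\le K,\quad F_j\in\widehat R_\beta,\quad \operatorname{ord}F_j\ge0. \tag{3}$$
The integer $K$ does not depend on $\mathcal U$.

## 4. The separation bound

For $y=(y_1,\dots,y_K)\in\mathcal F^K$, put
$$\mathsf h(y)=\lim_{\mathcal U}\frac1L\sum_v\log\max(1,\|y_L\|_v),\qquad m_v=\min(0,\operatorname{ord}_vy_1,\dots,\operatorname{ord}_vy_K).$$
Then $\mathsf h(y)\le\sum_j\mathsf h(y_j)$.

**Lemma 6.** *Let $W\subset\sum_jRy_j$ be a $k$-vector space of finite dimension $n\ge2$. For each $v\in S$, let $\mathcal B_v$ be a basis of $W$. Then*
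$$\sum_{v\in S}\ \sum_{g\in\mathcal B_v}(\operatorname{ord}_vg-m_v)\le n\,\mathsf h(y). \tag{4}$$

*Proof.* Fix a basis $f_1,\dots,f_n$ of $W$ and put $x_L=(f_{1,L},\dots,f_{n,L})$. The elements of $\mathcal B_v$ are independent linear forms in the $f_i$. Since the $f_i$ are linearly independent, $x_L$ avoids any given finite union of proper subspaces for almost all $L$. The subspace theorem therefore gives, for almost all $L$,
$$-\sum_{v\in S}\sum_{g\in\mathcal B_v}\log|g_L|_v\le n\sum_{v\notin S}\log\|x_L\|_v+\varepsilon\log H(x_L).$$
Monomials are $S$-units, so
$$\sum_{v\notin S}\log\|x_L\|_v\le\sum_{v\notin S}\log\max(1,\|y_L\|_v)+O(1).$$
After division by $L$, the right side tends to $\mathsf h(y)+\sum_{v\in S}m_v$. The limit of $\log H(x_L)/L$ is finite. Take limits and let $\varepsilon\to0$. ∎

### An exchange of bases

Let $A$ be a Laurent polynomial ring as above, and let $P=(P_1,\dots,P_K)\in A^K$ be nonzero. Let $M$ be the set of monomials $x^\alpha$ with $\alpha\in[-N,N]^d\cap\mathbb Z^d$. Let $V\subset A^K$ be the $k$-space with basis
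$$\{\gamma\mathbf e_j:\gamma\in M,\ 1\le j\le K\},$$
where the $\mathbf e_j$ are the unit vectors. Let $M'$ be the set of $\gamma=x^\alpha$ with $\gamma P\in V$. Then $|M'|/|M|\to1$ as $N\to\infty$. By symmetry, $\sum_{\gamma\in M}\operatorname{ord}_v\gamma=0$ for each $v\in S$.

Fix $v\in S$. Order the monomials $x^\alpha$ first by $\operatorname{ord}_v$ and then lexicographically. This total order is compatible with multiplication. Let $\gamma_v$ be the least monomial occurring in $P$, say in $P_{j_v}$, and put $w_v(P)=\operatorname{ord}_v\gamma_v$.

> **(E)** In the given basis of $V$, replace $\gamma\gamma_v\mathbf e_{j_v}$ by $\gamma P$ for every $\gamma\in M'$. The result is again a basis.

Indeed, the coefficients of the new vectors on the removed vectors form a triangular matrix with nonzero diagonal.

**Proposition 7 (separation).** *Let $y_1,\dots,y_K\in\mathcal F$ be linearly independent over $R'$. For every nonzero $P\in(R')^K$ and every $v\in S$,*
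$$\operatorname{ord}_v\Big(\sum_jy_jP_j\Big)\le w_v(P)+K\,\mathsf h(y).$$

*Proof.* Choose $A\subset R'$ containing the $P_j$, and put $f=\sum y_jP_j$. The map $Q\mapsto\sum y_jQ_j$ is injective on $V$, so its image $W$ has dimension $K|M|$.

At each place other than $v$, use the basis $\{\gamma y_j\}$ of $W$. Its contribution to the left side of (4) is nonnegative. At $v$, use the image of the basis (E). Its contribution is at least
$$\sum_{\gamma\in M'}\big(\operatorname{ord}_v(\gamma f)-m_v-\operatorname{ord}_v(\gamma\gamma_v)\big)\ge|M'|\big(\operatorname{ord}_vf-w_v(P)\big).$$
Lemma 6 gives $|M'|(\operatorname{ord}_vf-w_v(P))\le K|M|\,\mathsf h(y)$. Let $N\to\infty$. ∎

Taking $K=1$ and $y_1=1$ shows that $\operatorname{ord}_vQ$ is the least $v$-order of a monomial occurring in $Q$, for every nonzero $Q\in R$. We record three consequences.

First, by (2),
$$\max_\gamma\mathsf h(\gamma)\le\mathsf h(Q)\le|S|\max_\gamma\mathsf h(\gamma), \tag{5}$$
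where $\gamma$ runs over the monomials occurring in $Q$.

Second, fix representatives of the monomials modulo constants. Every element of $\widehat R$ then has a unique expansion $\sum c_\gamma\gamma$, with $c_\gamma\in k$ and only finitely many terms below any given order. Its order is the least order of a term. These series add and multiply formally. Elements of $\widehat R_\beta$ involve only monomials from $\Gamma_\beta$, up to constants.

Third, Proposition 7 extends by continuity. If $y_1,\dots,y_K$ are linearly independent over $R'$, and $P_1,\dots,P_K\in\widehat{R'}$ are not all zero, then
$$\operatorname{ord}\Big(\sum_jy_jP_j\Big)\le\min_j\operatorname{ord}P_j+K\,\mathsf h(y). \tag{6}$$
In particular, the $y_j$ remain linearly independent over $\widehat{R'}$.

The coefficients in (3) need not be independent. The next result replaces them by independent ones while controlling heights.

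**Proposition 8.** *Let $y_1,\dots,y_K\in\mathcal F$, not all zero, have heights at most $\eta$. There are $z_1,\dots,z_m\in\mathcal F$ with $m\le K$, linearly independent over $R'$, such that*
$$y_j=\sum_lN_{jl}z_l,\qquad N_{jl}\in R',$$
*and all $z_l$ and $N_{jl}$ have height at most $K^3\eta$.*

*Proof.* First suppose that $K\ge2$ and that the $y_j$ span a space of dimension $K-1$ over the fraction field of $R'$. We find a relation $\sum P_jy_j=0$ with $P\ne0$ and $\mathsf h(P_j)\le K^2\eta$.

Take a nonzero relation $P$ over some Laurent polynomial ring $A\subset R'$. Since $A$ is factorial, we may assume that the $P_j$ have no common factor. Multiplying by a monomial, we may also assume that the monomial $1$ occurs in $P$. Then $w_v(P)\le0$ for all $v\in S$.

Every relation over $A$ has the form $QP$ with $Q\in A$. The highest and lowest degrees in each variable add under multiplication. Hence $QP\in V$ exactly when $Q$ lies in the span of $M'$. So the kernel of the map $V\to\mathcal F$, $(Q_j)\mapsto\sum y_jQ_j$, is spanned by the vectors $\gamma P$ with $\gamma\in M'$. Let $W$ be the image.

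By (E), for each $v$ the vectors that were not replaced map to a basis of $W$. This basis contributes at least
$$-\sum_{\gamma\in M'}\big(\operatorname{ord}_v\gamma+w_v(P)\big)$$
to (4). Summing over $v$ and using (2) gives
$$-|M'|\sum_{v\in S}w_v(P)\le K|M|\,\mathsf h(y).$$
Letting $N\to\infty$, we obtain $\mathsf h(P_j)\le-\sum_vw_v(P)\le K^2\eta$.

In general, reorder so that $y_1,\dots,y_m$ is a maximal independent subfamily. For each $j>m$, the case just treated gives
$$\Delta_jy_j=\sum_{l\le m}P_{jl}y_l,\qquad\Delta_j\ne0,$$
with coefficients in $R'$ of height at most $K^2\eta$. Put $\Delta=\prod_{j>m}\Delta_j$ and $z_l=y_l/\Delta$. Each $N_{jl}$ is then $0$, $\Delta$ or $P_{jl}\Delta/\Delta_j$, and the stated bounds follow. ∎

## 5. Transcendence

By Lemmas 4 and 5, Theorem 2 follows from the next statement.

**Theorem 9.** *Let $k_0\subset\mathbb C$ be a number field and $\beta\in k_0$ with $|\beta|>1$. If an algebraic number $\xi$ has finite rank in base $\beta$, over $k_0$, along some infinite set, then $\xi\in k_0$.*

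*Proof.* Use Sections 3 and 4 with $k=k_0(\xi)$, and put $R_0=k_0[\Gamma_\beta]$. In (3), the $y_j$ are families in $k_0$, and the $F_j$ lie in the closure $\widehat R_0$ of $R_0$.

Among $1,y_1,\dots,y_K$, choose a maximal $R_0$-independent subfamily $z_1=1,z_2,\dots,z_m$. Clearing denominators in (3) gives
$$\Delta\xi=\sum_lz_lG_l,\qquad 0\ne\Delta\in R_0,\quad G_l\in\widehat R_0 .$$

The $z_l$ are also independent over $R_\beta$. Indeed, expand a relation over $R_\beta$ in a basis of $k$ over $k_0$. Since the $z_l$ are families in $k_0$, each coordinate is a relation over $R_0$.

Now $\Delta\xi\in R_\beta$ and $z_1=1$, so (6) gives $\Delta\xi=G_1$. Expand both sides using representatives from $\Gamma_\beta$. Proportional elements of $\Gamma_\beta$ differ by a power of $\beta$, which lies in $k_0$. Hence the expansions of $\Delta$ and $G_1$ have coefficients in $k_0$. Comparing coefficients at a monomial occurring in $\Delta$ gives $\xi\in k_0$. ∎

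## 6. Several bases

Let $r\ge2$, and let $\beta_1,\dots,\beta_r\in k$ be pairwise multiplicatively independent with $|\beta_i|>1$. Write $\Gamma_i$ and $R_i$ for $\Gamma_{\beta_i}$ and $R_{\beta_i}$. Define
$$\rho_i=\left(\frac{\log|\beta_i|_v}{\log|\beta_i|_{v_0}}\right)_{v\in S}\in\mathbb R^S .$$
These vectors are distinct. Indeed, the logarithmic map on $S$-units has discrete image and finite kernel, so $\rho_i=\rho_j$ would make $\beta_i$ and $\beta_j$ multiplicatively dependent.

**Number the bases so that $\rho_1$ has the largest Euclidean norm.** Define a homomorphism $\lambda:\Gamma\to\mathbb R$ by
$$\lambda(\gamma)=\|\rho_1\|^2\operatorname{ord}\gamma-\sum_{v\in S}\rho_{1,v}\operatorname{ord}_v\gamma .$$
It vanishes on constants and satisfies $|\lambda(\gamma)|\ll\mathsf h(\gamma)$. For $\gamma\in\Gamma_i$ we have $\operatorname{ord}_v\gamma=\rho_{i,v}\operatorname{ord}\gamma$, so
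$$\lambda(\gamma)=\kappa_i\operatorname{ord}\gamma,\qquad\kappa_i=\|\rho_1\|^2-\langle\rho_1,\rho_i\rangle .$$
Here $\kappa_1=0$, while $\kappa_i\ge\frac12\|\rho_1-\rho_i\|^2>0$ for $i\ge2$.

Let $\Sigma$ be the semigroup of products $\gamma_2\cdots\gamma_r$ with $\gamma_i\in\Gamma_i$ and $\operatorname{ord}\gamma_i\ge0$. Since $\kappa_2,\dots,\kappa_r>0$, there is a $c\ge1$, independent of $\mathcal U$, such that
$$\mathsf h(\gamma)\le c\,\lambda(\gamma),\qquad\operatorname{ord}\gamma\ge\lambda(\gamma)/c\qquad(\gamma\in\Sigma). \tag{7}$$

**Proposition 10.** *Let each $\xi_i$ have finite rank in base $\beta_i$, over $k$, along the same set $\mathcal L$. Suppose that $G\in k[Z_1,\dots,Z_r]$ satisfies*
$$G(\xi_1,\dots,\xi_r)=0,\qquad\partial_1G(\xi_1,\dots,\xi_r)\ne0 .$$
*Then there is a constant $C$, independent of $\mathcal U$, such that $\xi_1$ is a root in $\Omega$ of a nonzero polynomial over $\mathcal F$ whose degree and coefficient heights are at most $C$. If $G$ has degree $1$ in $Z_1$, then $\xi_1\in\mathcal F$.*

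*Proof.* In this proof, "bounded" and $O(\cdot)$ are uniform in $\mathcal U$. Let $D$ be the degree of $G$ in $Z_1$.

*Step 1: lifting the relation.* Apply Proposition 8 over $R_1$ to $1$ and the coefficients in the representation (3) of $\xi_1$. This gives
$$\xi_1=\sum_{j=1}^my_jF_j,\qquad F_j\in\widehat R_1,\quad\operatorname{ord}F_j\ge-O(1).$$
Here $m$ is bounded, and the $y_j$ are independent over $R_1$ and have bounded height. Put $F=(F_1,\dots,F_m)$. For indeterminates $X=(X_1,\dots,X_m)$, define
$$\Lambda(X)=\sum_jy_jX_j,\qquad\Phi(X)=G(\Lambda(X),\xi_2,\dots,\xi_r)\in\Omega[X].$$
Then $\Phi(F)=0$.

Substitute the representations (3) of $\xi_2,\dots,\xi_r$ and expand. This writes $\Phi$ as a sum of boundedly many terms $Y\Psi$. In each term, $Y\in\mathcal F$ has bounded height, and the coefficients of $\Psi\in\widehat R[X]$ involve only monomials from $\Sigma$, up to constants.

Apply Proposition 8 over $R$ to the elements $Y$. We obtain
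$$\Phi=\sum_lz_l\Phi_l,\qquad\Phi_l\in\widehat R[X],\quad\deg\Phi_l\le D,$$
where the $z_l$ are independent over $R$ and have bounded height. By (6),
$$\Phi_l(F)=0\quad\text{for all }l. \tag{8}$$
By (5), each monomial $\gamma$ occurring in a coefficient of $\Phi_l$ is an element of $\Sigma$ times a monomial of bounded height. So (7) gives
$$\mathsf h(\gamma)\le c\,\lambda(\gamma)+O(1),\qquad\operatorname{ord}\gamma\ge\lambda(\gamma)/c-O(1). \tag{9}$$

*Step 2: extracting equations over $R_1$.* Let $B\ge1$ be a parameter. Until $B$ is fixed, implied constants are also independent of $B$. Split
$$\Phi_l=\Phi_l^{\le}+\Phi_l^{>},$$
where $\Phi_l^{\le}$ collects the terms of the coefficients whose monomials satisfy $\lambda(\gamma)\le B$.

By (9), these monomials have height $O(B)$, and hence order $O(B)$. There are therefore only finitely many of them. Group them by cosets of $k^*\Gamma_1$, and choose from each coset a monomial $\gamma_\nu$ that occurs. Then
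$$\Phi_l^{\le}=\sum_\nu\gamma_\nu Q_{l\nu},\qquad Q_{l\nu}\in R_1[X].$$
The $Q_{l\nu}$ have degree at most $D$, and by (5) their coefficients have height $O(B)$. We do not need a bound on the number of these polynomials.

The series $F_j$ involve only monomials from $\Gamma_1$, and $\lambda$ is constant on each coset. Hence $\gamma_\nu Q_{l\nu}(F)$ is exactly the part of the series $\Phi_l(F)$ supported on the coset of $\gamma_\nu$. By (8),
$$Q_{l\nu}(F)=0\quad\text{for all }l,\nu .$$

*Step 3: the equations have full rank.* Suppose that the gradients $\nabla Q_{l\nu}(F)$ have rank less than $m$. Their entries lie in the domain $\widehat R_1$, so some nonzero $u\in\widehat R_1^{\,m}$ is orthogonal to all of them. Then $u\cdot\nabla\Phi_l^{\le}(F)=0$ for every $l$, and so
$$\partial_1G(\xi_1,\dots,\xi_r)\sum_jy_ju_j=u\cdot\nabla\Phi(F)=\sum_lz_l\,\big(u\cdot\nabla\Phi_l^{>}(F)\big).$$

Put $\mu=\min_j\operatorname{ord}u_j$. The first factor on the left is a nonzero complex constant, so it has order $0$. By (6), the left side has order at most $\mu+O(1)$. By (9) and the bounds on $z_l$ and $F_j$, the right side has order at least $\mu+B/c-O(1)$.

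This is impossible once $B$ exceeds a constant independent of $\mathcal U$. Fix such a $B$. Among the $Q_{l\nu}$ we can now select $Q_1,\dots,Q_m$ with linearly independent gradients at $F$. They vanish at $F$, have degree at most $D$, and have coefficients in $\mathcal F$ of bounded height.

If $D=1$, this is a nonsingular linear system over $\mathcal F$. Then $F\in\mathcal F^m$, and so $\xi_1=\Lambda(F)\in\mathcal F$.

*Step 4: elimination.* Put $E=((m+1)D)^m$. Consider the $(E+1)^{m+1}$ polynomials
$$Q_1^{\alpha_1}\cdots Q_m^{\alpha_m}\Lambda^s,\qquad 0\le\alpha_1,\dots,\alpha_m,s\le E .$$
They have degree at most $(m+1)DE$. So they lie in an $\mathcal F$-space of dimension at most
$$((m+1)DE+1)^m\le E(E+1)^m,$$
and they are linearly dependent. Their coefficient matrix has bounded size and entries of bounded height. Cramer's rule therefore gives an identity
$$\sum_\alpha Q_1^{\alpha_1}\cdots Q_m^{\alpha_m}\,\Theta_\alpha(\Lambda)=0,$$
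where the $\Theta_\alpha\in\mathcal F[Z]$ are not all zero, have degree at most $E$, and have coefficients of bounded height.

Let $q$ be the least value of $|\alpha|=\sum\alpha_i$ with $\Theta_\alpha\ne0$. Substitute $X=F+X'$ and take the homogeneous part of degree $q$ in $X'$:
$$\sum_{|\alpha|=q}\Theta_\alpha(\xi_1)\prod_{i=1}^m\big(\nabla Q_i(F)\cdot X'\big)^{\alpha_i}=0 .$$
The $m$ linear forms here are independent. Hence $\Theta_\alpha(\xi_1)=0$ whenever $|\alpha|=q$, and one of these polynomials is nonzero. ∎

Because $C$ is independent of $\mathcal U$, Proposition 10 gives information at all large scales. We use this through the classical argument behind Gelfond's transcendence criterion.

**Theorem 11.** *Let $\beta_1,\dots,\beta_r\in k$ be pairwise multiplicatively independent, with $|\beta_i|>1$. Let $\xi_i\notin k$ have finite rank in base $\beta_i$, over $k$, along the set of all positive integers. Then $\xi_1,\dots,\xi_r$ are algebraically independent.*

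*Proof.* Each $\xi_i$ is transcendental by Theorem 9. Suppose that they are algebraically dependent. Pass to a minimal dependent subfamily, which has at least two members, and number it as at the start of this section.

Then $\xi_2,\dots,\xi_r$ are algebraically independent. Clear denominators in the minimal polynomial of $\xi_1$ over $k(\xi_2,\dots,\xi_r)$. By separability, the resulting polynomial $G$ satisfies the hypotheses of Proposition 10. Let $C\ge1$ be the constant given there.

Fix $T>0$. We claim that for every large $L$ there is a nonzero $\Theta_L\in k[Z]$ of degree at most $C$, with coefficients of Weil height at most $(C+1)L$, such that
$$|\Theta_L(\xi_1)|\le e^{-TL}.$$
If this failed for infinitely many $L$, we could choose $\mathcal U$ to contain the set of those $L$. But Proposition 10 provides such a polynomial for almost all $L$. This proves the claim.

The implied constants below are independent of $T$. The leading coefficient of $\Theta_L$ has modulus at least $e^{-O(L)}$. So for large $T$, the polynomial $\Theta_L$ is nonconstant and has a root $\zeta_L$ with
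$$|\xi_1-\zeta_L|\le e^{-(T/C-O(1))L}.$$
The algebraic numbers $\zeta_L$ have bounded degree and Weil height $O(L)$. By Liouville's inequality, either $\zeta_L=\zeta_{L+1}$ or $|\zeta_L-\zeta_{L+1}|\ge e^{-O(L)}$.

For $T$ large enough, the second alternative is impossible for all large $L$. Thus $(\zeta_L)$ is eventually constant. Its limit $\xi_1$ is then algebraic, a contradiction. ∎

**Proof of Theorem 3.** Combine Theorem 11 with Lemmas 4 and 5. ∎

**Proof of Theorem 1.** Take $k=\mathbb Q$. Finite rank is preserved by rational affine maps, so Lemma 4 applies to $\xi$ in each base.

If the limit superior were finite, $\xi$ would have finite rank in both bases along all positive integers. Theorem 11 with $\xi_1=\xi_2=\xi$ rules this out.

Suppose now that the quotient is bounded along an infinite set $\mathcal L$. Then $\xi$ has finite rank in both bases along $\mathcal L$. Proposition 10 with $G=Z_1-Z_2$ shows that $\xi$ equals, in $\Omega$, some $z=(z_L)\in\mathcal F$. So for every $T$ there are infinitely many $L$ with
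$$z_L\in\mathbb Q,\qquad h(z_L)\le(\mathsf h(z)+1)L,\qquad|\xi-z_L|\le e^{-TL}.$$
Since $\xi$ is irrational, it is a Liouville number. ∎
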